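\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\renewcommand{\L}{\mathcal{L}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}
\title[Generic automorphisms interpret every theory]
{Generic automorphisms of simple theories interpret every theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every consistent first order theory $S$ there is a simple theory $T$
whose generic automorphisms are axiomatizable, by a theory that faithfully
interprets $S$. In particular, the theory of a generic automorphism can have
the strict order property, and it can interpret arithmetic while $T$ is
decidable.
\end{abstract}
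\maketitle

\section{Introduction}

Let $T$ be a model complete theory in a language $\L$. Add a function symbol
$\sigma$ to obtain $\L_\sigma$, and let $T_\sigma$ be $T$ together with the
axioms saying that $\sigma$ is an $\L$-automorphism. When $T_\sigma$ has a
model companion, it is written $TA$ and called the theory of a generic
automorphism. The subject goes back to Lascar \cite{Lascar}, and its main
example is $ACFA$ \cite{CH}. There are two basic problems: for which $T$ does
$TA$ exist, and how complicated can $TA$ be?

For stable $T$, Baldwin and Shelah \cite{BS} characterized the existence of
$TA$, and Chatzidakis and Pillay \cite{CP} proved that all its completions are
simple. For unstable $T$ the known results are negative. Kikyo \cite{K} showed
that $TA$ does not exist if $T$ lacks the independence property, or if
$T_\sigma$ has the amalgamation property. Kikyo and Shelah \cite{KS} showed
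that it does not exist if $T$ has the strict order property. Recently,
Beyarslan and Kowalski \cite{BK1,BK2} excluded the completions of $ACFA$ and
many theories of PAC fields. These results support the conjecture, recalled in
\cite{BK1}, that $TA$ exists only for stable $T$. Pillay's conjecture on the
finite cover property, stated in \cite{KS}, implies it. It would follow that
every theory of the form $TA$ is simple. In his study of the stable case,
Shelah \cite{Sh} also raised the question of whether $TA$ can have a completion
with the strict order property.

We show that there is no bound at all on the complexity of $TA$. Every
consistent theory is faithfully interpreted, without parameters, in $TA$ for
some simple theory $T$ with quantifier elimination. More precisely, every
structure with an automorphism is elementarily equivalent to the restriction
of a generic automorphism to a definable set. This applies to ordered fields
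with an automorphism and to models of set theory alike.

Thus the conjectures above fail, and so does the tameness of $TA$ that they
predict. The theorem of Kikyo and Shelah cannot be extended from $T$ to $TA$.
The theorem of Chatzidakis and Pillay cannot be extended from stable to simple
$T$, even if its conclusion is weakened to any nontrivial condition that passes
to interpretable theories. Model complete theories of ordered structures with
an automorphism were previously obtained by imposing extra axioms on $\sigma$
\cite{KT,LP}. Here there are none.

The idea is to imitate Morleyization, although $T$ may not mention $\sigma$.
We record the truth of an $\L_\sigma$-formula by the presence of an element on
which $\sigma$ agrees with an $\L$-definable bijection. False records are
excluded by colourings: if $T$ says that $y$ and $g(y)$ have different colours,
then no automorphism sends $y$ to $g(y)$. The colourings produce new formulas,
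so the two steps are repeated $\omega$ times. That finite definable partitions
obstruct equations in $\sigma$ already appears in \cite[Section 4]{K}. Our
colourings are relatives of the generic predicates of \cite{CP}, and we use the
classical fact that a map without fixed points can be coloured with three
colours.

Below, languages are many-sorted and sorts may be empty. Section 3 explains how
to return to one sort. We include a symbol for $\sigma^{-1}$ in $\L_\sigma$,
which has no effect on model companions, and we use the notation $U_\sigma$ for
any theory $U$. The letters $a,b,e,t$ denote finite tuples of elements and
$x,y,z$ finite tuples of variables. For $j\in\Z$, the structure $A^{[j]}$ and
the formula $\chi^{[j]}$ are obtained from $A$ and $\chi$ by replacing $\sigma$
with $\sigma^j$.

\section{Main Theorem}

\begin{theorem}\label{main}
Let $\K$ be a one-sorted language consisting of relation symbols of positive
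arity, and let $S$ be a consistent $\K_\sigma$-theory which says that $\sigma$
is a $\K$-automorphism. There are a complete simple theory $T$ with quantifier
elimination, in a language $\L\supseteq\K$ of size $|\K|+\aleph_0$, and an
existential $\L_\sigma$-formula $\delta(v)$ without parameters, such that:
\begin{enumerate}
\item $T_\sigma$ has a model companion $TA$;
\item if $N\models TA$, the $\K_\sigma$-structure induced on $\delta(N)$ is a
model of $S$;
\item every model of $S$ is elementarily equivalent to $\delta(N)$ for some
$N\models TA$.
\end{enumerate}
\end{theorem}

The proof occupies this section. Claims 1--4 concern a general class of
universal theories. Claims 5 and 6 construct the member of this class whose
model companion is $T$.

\subsection*{Colouring theories}
We consider languages $\L$ of the following kind. There is a sort $V$, and the
other sorts are called \emph{tapes}. Each tape $W$ has function symbols
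$f,f^{-1}\colon W\to W$ and finitely many (possibly no) unary function symbols
from $W$ to other sorts, called \emph{projections}. We write $\pi(w)$ for the
tuple of projections of $w$. On $V$, we let $f$ denote the identity. A
\emph{shift} is a tuple of terms
\[
g(y_1,\dots,y_m)=(f^{k_1}y_{s(1)},\dots,f^{k_m}y_{s(m)}),
\]
where $k_i\in\Z$ and $s$ is a permutation respecting the sorts.

The remaining symbols are relation symbols. They come in triples, written
$c(y)=0$, $c(y)=1$, $c(y)=2$ with $y$ nonempty, and we call $c$ a
\emph{colouring}. Each colouring is assigned a \emph{level} in $\omega$, a
shift $g_c(y)$ and a \emph{guard} $\varphi_c(y)$. The guard is a
quantifier-free $\L$-formula which has $g_c(y)\ne y$ as a conjunct and mentions
only colourings of lower level.

The associated \emph{colouring theory} $U$ is universal. It says that on each
tape $f$ is a bijection without cycles and with inverse $f^{-1}$, that each
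colouring gives each tuple of the right sorts exactly one colour, and that each
colouring obeys its \emph{rule}
\[
\varphi_c(y)\ \to\ c(y)\ne c(g_c(y)).
\]
No axiom relates the projections to $f$, so the sequence
$(\pi(f^iw))_{i\in\Z}$ is arbitrary.

A \emph{frame} is a structure for the function symbols of $\L_\sigma$
satisfying the axioms of $U_\sigma$ that do not mention colours. An element $u$
of a frame is \emph{recurrent} if $\sigma^du=f^ku$ for some $d\ne0$ and some
$k$. The orbit of a non-recurrent element under $\sigma$ and $f$ is a
\emph{standard orbit}: in a tape, a copy of $\Z^2$ with $\sigma$ and $f$ as the
unit translations, and in $V$, a copy of $\Z$ with $\sigma$ as the successor.
We shall use two facts.
\begin{enumerate}
\item[(R1)] If $g$ is a shift and $\sigma^jb=g(b)$ with $j\ne0$, then all
entries of $b$ are recurrent.
\item[(R2)] Every finite set of recurrent elements is contained in a tuple $b$
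with $\sigma b=g(b)$ for some shift $g$.
\end{enumerate}
For (R1), note that $\sigma^{jn}b=g^n(b)$ for all $n$, and that some positive
power of $g$ acts on each coordinate as a power of $f$. For (R2), concatenate
tuples $(u,\sigma u,\dots,\sigma^{d-1}u)$ with $d>0$ and $\sigma^du=f^ku$.

\begin{claim}\label{colour}
Let $A$ be a frame on which the colourings of level lower than that of $c$ have
been defined $\sigma$-invariantly. Suppose that $c$ has been defined
$\sigma$-invariantly on a $\sigma$-invariant set $D$ of tuples, and that its
rule holds at $t$ whenever $t,g_c(t)\in D$. Assume that
\begin{equation}\tag{$*$}
\text{no $t\notin D$ satisfies $\varphi_c(t)$ and $g_c(t)=\sigma^jt$ for some
$j\in\Z$.}
\end{equation}
Then $c$ extends to a $\sigma$-invariant colouring of $A$ obeying its rule.
Condition $(*)$ holds if $\sigma=\id$, or if $D$ contains all tuples of
recurrent elements.
\end{claim}

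\begin{proof}
Form a graph on the $\sigma$-orbits of tuples by joining the orbits of $t$ and
$g_c(t)$ whenever $\varphi_c(t)$ holds. Since $g_c$ is a bijection commuting
with $\sigma$, each vertex has at most two neighbours. The vertices in $D$ are
properly coloured, and by $(*)$ there is no loop at any other vertex.
Well-order the other vertices and give each in turn a colour not yet used on
its neighbours. The last assertion follows from (R1) and the conjunct
$g_c(y)\neq y$ of the guard.
\end{proof}

An extension $A\subseteq B$ of models of $U_\sigma$ is \emph{free} if every
recurrent element of $B$ lies in $A$.

\begin{claim}\label{amalg}\leavevmode
\begin{enumerate}
\item Suppose that $A_i\models U$ for $i\in I$, and that any two of them
intersect in a common substructure. Then their union can be made a model of $U$
extending each $A_i$.
\item If $A\models U_\sigma$ and $B\models U$ extends the $\L$-reduct of $A$,
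then some free extension of $A$ contains $B$ as an $\L$-substructure.
\end{enumerate}
\end{claim}

\begin{proof}
(1) The functions are unary, so they are already defined on the union. Apply
Claim \ref{colour} with $\sigma=\id$, by induction on the level, taking for $D$
the set of tuples contained in some $A_i$. The rules hold on $D$ because guards
are quantifier-free and each $A_i$ is closed under shifts.

(2) For $i\in\Z$ choose $\L$-extensions $B_i$ of $A$, pairwise intersecting in
$A$, and isomorphisms $h_i\colon B\to B_i$ extending $\sigma^i$, with
$h_0=\id$. Define $\sigma$ on $B_i$ to be $h_{i+1}h_i^{-1}$. The union of the
$B_i$ is then a frame whose recurrent elements lie in $A$. Apply Claim
\ref{colour} to this frame, by induction on the level, with $D$ the set of
tuples contained in some $B_i$.
\end{proof}

In particular, $U$ has disjoint amalgamation. Taking $A$ empty in (2), we see
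that every model of $U$ embeds in a model of $U_\sigma$.

A \emph{recurrent formula} is one of the form
\[
\exists y\,(\sigma y=g(y)\wedge\psi(y,z)),
\]
where $g$ is a shift and $\psi$ is a quantifier-free $\L_\sigma$-formula. The
tuple $y$ may be empty.

\begin{claim}\label{local}
For every quantifier-free $\L_\sigma$-formula $\theta(x,z)$ there is a finite
disjunction $\rho_\theta(z)$ of recurrent formulas such that, for all
$A\models U_\sigma$ and $a\in A$, we have $A\models\rho_\theta(a)$ if and only
if $\theta(x,a)$ has a solution in a free extension of $A$.
\end{claim}

\begin{proof}
Call a recurrent formula $\rho(z)$ \emph{sufficient} if, whenever it holds of a
tuple $a$ in a model of $U_\sigma$, the formula $\theta(x,a)$ has a solution in
a free extension of that model. We show that if $N\models U_\sigma$ and
$N\models\theta(e,a)$, then $a$ satisfies a sufficient formula in $N$. By
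compactness, $\exists x\,\theta$ then implies a finite disjunction
$\rho_\theta$ of sufficient formulas. This proves the claim, because by (R1)
the truth of $\rho_\theta(a)$ passes down from a free extension.

\emph{Choice of the formula.}
A \emph{cell} is a pair $(c,t)$, where $c$ is a colouring and $t$ is a tuple of
$N$ of the right sorts. Let $F$ be the least set of cells which contains those
occurring in the evaluation of $\theta(e,a)$ and, together with any $(c,t)$,
those occurring in the evaluation of $\varphi_c(t)$. As levels decrease, $F$ is
finite. Let $X\subseteq N$ be a finite set containing $e$, $a$, and the values
of all subterms of $\theta(e,a)$ and of $\varphi_c(t)$ for $(c,t)\in F$. It
contains $t$ and $g_c(t)$ for each $(c,t)\in F$.

By (R2), choose $b$ containing the recurrent elements of $X$, with
$\sigma b=g(b)$. Let $E$ be the $\L_\sigma$-substructure generated by $b$ and
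$a$, and put $X_0=X\cap E$ and $X_1=X\setminus E$. No element of $X_1$ is
recurrent. Hence there is $r\ge1$ such that $\sigma^iu=u'$ with $u,u'\in X_1$
implies $|i|\le r$. For $u\in X_0$ fix a term $\tau_u(y,z)$ with
$u=\tau_u(b,a)$. Consider the following finitely many formulas, where the
subscripts of $\tau$ range over $X_0$:
\begin{itemize}
\item $\tau_u=z_l$, for each entry $z_l$ of $z$;
\item $\sigma^i\tau_u=\tau_{u'}$, for $|i|\le r$;
\item $h(\tau_u)=\tau_{u'}$, for each function symbol $h$ of $\L$ of the right
sorts;
\item $c(\tau_{u_1},\dots,\tau_{u_m})=k$, for $(c,(u_1,\dots,u_m))\in F$ and
$k<3$.
\end{itemize}
Let $\psi(y,z)$ say that each has the truth value that it has at $(b,a)$ in
$N$. We prove that $\exists y\,(\sigma y=g(y)\wedge\psi(y,z))$ is sufficient.

\emph{The frame.}
Suppose that $A\models U_\sigma$ and $A\models\psi(b',a')$. Let $Y\subseteq N$
be the union of the orbits of the elements of $X_1$ under $\sigma$ and $f$. It
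is a union of standard orbits and is disjoint from $E$. Let $A'$ be the
disjoint union of $A$, $Y$, and one further standard orbit in each sort. Define
$\iota\colon X\to A'$ by $\iota u=\tau_u(b',a')$ on $X_0$ and $\iota u=u$ on
$X_1$. By $\psi$, the map $\iota$ is injective and $\iota a=a'$.

If $t,t'$ are tuples from $X$ and one of them meets $X_1$, then for every
$i\in\Z$,
\begin{equation}\label{orbits}
\sigma^it=t'\text{ in }N\iff\sigma^i\iota t=\iota t'\text{ in }A'.
\end{equation}
Indeed, either equation matches an entry in $X_1$ with an entry in $X_1$, and
so forces $|i|\le r$. For such $i$, compare the two equations entry by entry.
For two entries in $X_0$ they agree by $\psi$. For two entries in $X_1$ they
are the same equation. In the mixed case both fail.

Now define the projections outside $A$. If $p$ is a projection, $u\in X_1$ and
$p(u)\in X$, put $p(\sigma^iu)=\sigma^i\iota(p(u))$ in $A'$ for all $i$. This
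is well defined by \eqref{orbits}, applied to the pairs $(u,p(u))$. The other
$\sigma$-orbits outside $A$ are infinite and no sort of $A'$ is empty, so $p$
can be defined on them in some way that commutes with $\sigma$. Now $A'$ is a
frame, its recurrent elements lie in $A$, and
\begin{equation}\label{terms}
\iota(h(u))=h(\iota u)\quad\text{whenever }u,h(u)\in X
\end{equation}
for every function symbol $h$ of $\L_\sigma$. For $u\in X_0$ this follows from
$\psi$, since then $h(u)\in X_0$. For $u\in X_1$ it holds by construction.

\emph{The colours.}
By induction on the level, we extend the colourings of $A$ to $A'$ so that
$c(\iota t)=c(t)$ for all $(c,t)\in F$. Consider a colouring $c$. By
\eqref{terms} and the induction hypothesis, for $(c,t)\in F$ we have
$g_c(\iota t)=\iota g_c(t)$, and $\varphi_c(\iota t)$ holds in $A'$ exactly
when $\varphi_c(t)$ holds in $N$.

If $(c,t)\in F$ and $t$ lies in $X_0$, then $c(\iota t)=c(t)$ by $\psi$. If
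$(c,t)\in F$ and $t$ meets $X_1$, give every $\sigma^i\iota t$ the colour
$c(t)$. This is well defined by \eqref{orbits}. Let $D$ consist of these tuples
and the tuples of $A$.

We check the rule on $D$. A tuple lies in $A$ exactly when its image under
$g_c$ does, and the rule holds in $A$. Up to a power of $\sigma$, the remaining
case is that $\varphi_c(\iota t)$ holds and $g_c(\iota t)=\sigma^i\iota t'$,
where $(c,t),(c,t')\in F$ and both tuples meet $X_1$. Then
$N\models\varphi_c(t)$, and $g_c(t)=\sigma^it'$ by \eqref{orbits}. The rule in
$N$ gives $c(t)\ne c(t')$, as required. So Claim \ref{colour} extends $c$ to
$A'$.

The resulting structure is a free extension of $A$. By \eqref{terms}, the
injectivity of $\iota$ and the choice of colours, it satisfies
$\theta(\iota e,a')$.
\end{proof}

Call a model of $U_\sigma$ \emph{closed} if it is existentially closed in each
of its free extensions. By Claim \ref{local}, the closed models are axiomatized
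over $U_\sigma$ by the $\forall\exists$-sentences
$\forall z\,(\rho_\theta\to\exists x\,\theta)$. Free extensions are preserved
by composition and by unions of chains, so the usual chain construction gives
every model of $U_\sigma$ a closed free extension.

\begin{claim}\label{simple}
$U$ has a model companion $T$, which is complete, simple and eliminates
quantifiers. Every closed model of $U_\sigma$ is a model of $T$.
\end{claim}

\begin{proof}
Let $\theta(x,z)$ be a quantifier-free $\L$-formula, and let
$a\in A\models U$. By amalgamation, whether $\theta(x,a)$ has a solution in a
model of $U$ extending $A$ depends only on the quantifier-free $\L$-type of
$a$. If $A\models U_\sigma$, this solvability is equivalent to
$\rho_\theta(a)$, by Claims \ref{amalg}(2) and \ref{local}. By compactness,
$\rho_\theta$ is equivalent modulo $U_\sigma$ to a quantifier-free
$\L$-formula. Every model of $U$ embeds in a model of $U_\sigma$, so this
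formula expresses solvability in all models of $U$. Hence the existentially
closed models of $U$ form an elementary class, whose theory $T$ eliminates
quantifiers. It is complete because there are no atomic sentences. Closed
models of $U_\sigma$ satisfy $T$ by Claim \ref{amalg}(2).

For simplicity, work in a monster model of $T$ and write $\gen A$ for the
substructure generated by $A$. Note that $\gen{A\cup B}=\gen A\cup\gen B$.
Call $A$ and $B$ independent over $C$ if $\gen A\cap\gen B\subseteq\gen C$.
Invariance, symmetry, monotonicity, transitivity and finite character are
immediate. Local character holds because finitely generated substructures are
countable. Extension follows from disjoint amalgamation and quantifier
elimination.

By the theorem of Kim and Pillay \cite{KP}, a theory is simple if it has such a
relation which also satisfies the independence theorem over models. So let
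$B_1,B_2$ be substructures intersecting in a model $M$, and let $a_1,a_2$ have
the same type over $M$, with $a_i$ independent from $B_i$ over $M$. Take a copy
$E=\gen{Ma}$ of $\gen{Ma_1}\cong\gen{Ma_2}$ meeting $B_1\cup B_2$ in $M$. Give
$E\cup B_i$ the structure of $\gen{B_ia_i}$. Claim \ref{amalg}(1) applies to
$E\cup B_1$, $E\cup B_2$ and $B_1\cup B_2$. Embed the result in the monster
model over $B_1\cup B_2$. The image of $a$ has the type of $a_i$ over $B_i$ for
$i=1,2$, and it is independent from $B_1\cup B_2$ over $M$.
\end{proof}

\subsection*{Markers}
An element $w$ of a tape is a \emph{marker of order $j$} if $\sigma^jw=fw$. A
model of $U_\sigma$ is \emph{unmarked} if it has no markers of any order.

Let $W$ be a tape of a frame, $a$ a tuple of the sorts of its projections, and
$\varepsilon=\pm1$. To \emph{adjoin a marker of order $\varepsilon$ over $a$}
is to add new elements $w_i$ $(i\in\Z)$ to $W$, with
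\[
fw_i=w_{i+1},\qquad \sigma w_i=w_{i+\varepsilon},\qquad
\pi(w_i)=\sigma^{\varepsilon i}a.
\]
The result is a frame. Each $w_i$ is a marker of order $\varepsilon$ and of no
other order.

Call an $\L_\sigma$-theory $\Theta\supseteq U_\sigma$ \emph{good for $U$} if:
\begin{enumerate}
\item[(G1)] its models are closed, and their markers have order $\pm1$;
\item[(G2)] $A\models\Theta$ implies $A^{[-1]}\models\Theta$;
\item[(G3)] every unmarked model of $U_\sigma$ embeds in a model of $\Theta$.
\end{enumerate}
A good theory has the following further property.
\begin{enumerate}
\item[(G4)] If $A\models\Theta$ and $j\in\Z$, then $A^{[j]}$ embeds in a model
of $\Theta$.
\end{enumerate}
For $j=\pm1$ this is clear. For any other $j$, including $0$, the structure
$A^{[j]}$ is unmarked, since a marker of order $i$ in it would be a marker of
order $ij$ in $A$. We need (G4) because a colouring which excludes an equation
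for $\sigma$ also excludes it for every power of $\sigma$.

Let $\L_0$ have the sort $V$ and one tape, with a single projection $\pi$ to
$V$. For each $R\in\K$ it has a colouring $c_R$ of tuples from $V$, of level
$0$, with the identity shift and the guard $y\neq y$. We identify $R(y)$ with
$c_R(y)=1$. Let $U_0$ be the associated colouring theory, and put
\[
\delta(v)\ \equiv\ \exists w\,(\sigma w=fw\wedge\pi(w)=v).
\]
Let $\Theta_0$ axiomatize the closed models $N$ of $(U_0)_\sigma$ whose markers
have order $\pm1$ and for which both $\delta(N)$ and $\delta(N^{[-1]})$ are
models of $S$. The latter set carries the structure induced by $N^{[-1]}$.

\begin{claim}\label{base}
$\Theta_0$ is good for $U_0$, and every model of $S$ is $\delta(N)$ for some
$N\models\Theta_0$.
\end{claim}

\begin{proof}
Condition (G1) holds by definition. So does (G2), since replacing $\sigma$ by
$\sigma^{-1}$ preserves closedness. Let $A\models(U_0)_\sigma$ be unmarked,
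possibly empty, and let $C\models S$. Add disjoint copies of $C$ and $C^{[-1]}$
to the sort $V$ of $A$. Give a new tuple the $c_R$-colour $1$ if it satisfies
$R$ in one of these copies, and the colour $0$ otherwise. Adjoin a marker of
order $1$ over each element of $C$ and a marker of order $-1$ over each element
of $C^{[-1]}$. Let $N$ be a closed free extension of the result. Markers are
recurrent, so $N$ has no further markers. Hence $\delta(N)=C$ and
$\delta(N^{[-1]})\cong C$, and $A\subseteq N\models\Theta_0$.
\end{proof}

Suppose now that $\Theta$ is good for a colouring theory $U$ in a language
$\L$. Define a colouring theory $U^+$, in a language $\L^+$, by adding:
\begin{itemize}
\item for each $\L_\sigma$-formula $\chi(z)$, a tape $W_\chi$ whose projections
have the sorts of $z$;
\item for each shift $g(y)$ of $\L$ and each quantifier-free $\L$-formula
$\varphi(y)$ with the conjunct $g(y)\ne y$ such that
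\[
\Theta\vdash\neg\exists y\,(\sigma y=g(y)\wedge\varphi(y)),
\]
a colouring with shift $g$ and guard $\varphi$, of level higher than all those
occurring in $\varphi$.
\end{itemize}
Let $\Theta^+$ consist of $\Theta$, the axioms for closed models of
$U^+_\sigma$ whose markers have order $\pm1$, and the \emph{marker axioms}
\begin{equation}\label{marker}
\forall z\,\bigl(\chi^{[\varepsilon]}(z)\leftrightarrow
\exists w\in W_\chi\,(\sigma^\varepsilon w=fw\wedge\pi(w)=z)\bigr)
\end{equation}
for all $\L_\sigma$-formulas $\chi$ and $\varepsilon=\pm1$.

\begin{claim}\label{step}
$\Theta^+$ is good for $U^+$ and is a conservative extension of $\Theta$.
\end{claim}

\begin{proof}
Condition (G1) holds by definition, and (G2) by the symmetry of the axioms.

Write $B^-$ for the $\L_\sigma$-reduct of a model $B$ of $U^+_\sigma$. Call
$(B,M)$ a \emph{correct pair} if $B^-\subseteq M\models\Theta$ and, whenever
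$w\in B$ is a marker of order $j$ in a new tape $W_\chi$, we have $j=\pm1$ and
$M\models\chi^{[j]}(\pi(w))$. We show that for each correct pair there is
$N\models\Theta^+$ with $B\subseteq N$ and $M\preceq N^-$. Taking $B$ empty
gives conservativity. If $B$ is unmarked, then (G3) for $\Theta$ provides an
$M$ making $(B,M)$ correct, so (G3) for $\Theta^+$ follows as well.

Given a correct pair, form the frame $\widehat B$ whose old sorts are those of
$M$ and whose new tapes are those of $B$. For all $\chi$, $\varepsilon=\pm1$
and $a$ with $M\models\chi^{[\varepsilon]}(a)$, adjoin to $W_\chi$ a marker of
order $\varepsilon$ over $a$. Since $\sigma$ is an $\L_\sigma$-automorphism of
$M$, every adjoined element $w$ satisfies
$M\models\chi^{[\varepsilon]}(\pi(w))$.

Take the old colourings from $M$. A new colouring $c$ concerns only old sorts,
and it is already defined on the set $D$ of tuples of $B^-$. Suppose that some
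$t\in M$ satisfied $\varphi_c(t)$ and $g_c(t)=\sigma^jt$. Then $M^{[j]}$ would
satisfy $\exists y\,(\sigma y=g_c(y)\wedge\varphi_c(y))$. By (G4), so would a
model of $\Theta$, contrary to the choice of $c$. Thus $(*)$ holds, and Claim
\ref{colour} extends $c$ to $M$. Now
$B\subseteq\widehat B\models U^+_\sigma$ and $\widehat B^-=M$, and
$(\widehat B,M)$ is correct.

Let $B_1$ be a closed free extension of $\widehat B$. Then $B_1^-$ is a free
extension of $M$. As $M$ is closed, it is existentially closed in $B_1^-$, so
$B_1^-\subseteq M_1$ for some $M_1\succeq M$. All markers of $B_1$ lie in
$\widehat B$, so $(B_1,M_1)$ is again correct. Repeating the construction gives
chains
\[
B\subseteq\widehat B\subseteq B_1\subseteq\widehat B_1\subseteq B_2
\subseteq\cdots,\qquad M\preceq M_1\preceq M_2\preceq\cdots.
\]
Let $N$ be the union of the first. It is closed, because the $B_k$ are closed
and closedness is a $\forall\exists$ condition. Its reduct $N^-$ is the union
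of the second chain, so $M\preceq N^-\models\Theta$. The adjoined markers give
the implication from left to right in \eqref{marker}. Correctness of the pairs
gives the converse, and also the condition on the orders of markers in the new
tapes. Hence $N\models\Theta^+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\L_{n+1}=\L_n^+$, $U_{n+1}=U_n^+$ and $\Theta_{n+1}=\Theta_n^+$, and let
$\L$, $U$ and $\Theta$ be the unions. Then $U$ is a colouring theory and
$|\L|=|\K|+\aleph_0$. Let $T$ be the model companion of $U$ given by Claim
\ref{simple}. By Claim \ref{step} and compactness, $\Theta$ is conservative
over each $\Theta_n$. So (2) and (3) follow from the definition of $\Theta_0$
and Claim \ref{base}, once we know that $\Theta$ is the model companion of
$T_\sigma$.

Every model of $\Theta$ is a closed model of $U_\sigma$. Indeed, a free
extension remains free in each $(\L_n)_\sigma$, and each formula belongs to one
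of these languages. Thus $\Theta\vdash T_\sigma$ by Claim \ref{simple}. By
\eqref{marker} with $\varepsilon=1$, every formula is equivalent modulo
$\Theta$ to an existential one. Thus $\Theta$ is model complete.

It remains to embed a given $A\models T_\sigma$ in a model of $\Theta$. By
compactness, it is enough to show that each existential sentence
$\exists x\,\theta(x)$ true in $A$ is consistent with $\Theta$. By Claim
\ref{local}, some disjunct
\[
\rho\ \equiv\ \exists y\,(\sigma y=g(y)\wedge\varphi(y))
\]
of $\rho_\theta$ holds in $A$, say with witness $b$. Models of $\Theta$ are
closed, so $\Theta\vdash\rho\to\exists x\,\theta$. It therefore suffices to
show that $\rho$ is consistent with $\Theta$. Since $\sigma$ commutes with the
other function symbols, the equation $\sigma y=g(y)$ allows us to eliminate
$\sigma$ and $\sigma^{-1}$ from $\varphi$. So we may assume that $\varphi$ is a
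quantifier-free $\L$-formula.

Suppose first that $g(b)=b$, which includes the case where $b$ is empty. Then
$b$ witnesses $\rho$ in $A^{[0]}$, and $A^{[0]}$ is unmarked. Choose $n$ with
$\rho$ in $(\L_n)_\sigma$. By (G3), $\rho$ is consistent with $\Theta_n$, and
hence with $\Theta$.

Suppose next that $g(b)\ne b$. We may add the conjunct $g(y)\ne y$ to
$\varphi$. If $\rho$ were inconsistent with $\Theta$, it would belong to
$(\L_n)_\sigma$ and be refuted by $\Theta_n$ for some $n$. Then $U_{n+1}$ would
have a colouring $c$ with shift $g$ and guard $\varphi$. In $A$ we would get
\[
c(b)\ne c(g(b))=c(\sigma b)=c(b),
\]
which is absurd. Hence $\Theta=TA$.
\end{proof}

\section{Consequences}

Any theory can be written in a relational language. Adding the axiom
$\sigma=\id$ puts it in the form required by Theorem \ref{main}, and (2) and
(3) then say that $\delta$ is a faithful interpretation.

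\begin{corollary}
For each of the following conditions there is a countable complete simple
theory $T$ with quantifier elimination such that $TA$ exists and the condition
holds.
\begin{enumerate}
\item Every completion of $TA$ has the strict order property.
\item Every countable complete theory is interpretable without parameters in
some completion of $TA$.
\item $T$ is decidable and $TA$ interprets Peano arithmetic, so that every
consistent extension of $TA$ is undecidable.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), take the theory of dense linear orders without endpoints. The order on
$\delta(N)$ is then the restriction of a relation of $\L$, so $T$ is unstable.
For (2), let $\K$ have $\aleph_0$ symbols of each arity and let $S$ say only
that $\sigma=\id$.

For (3), take Peano arithmetic. We check that the construction is effective.
The only point at issue is the enumeration of axioms for closedness. In the
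proof of Claim \ref{local}, the sufficient formula and the extension $A'$ of
$A$ were built from finite data. These are the set $X=X_0\cup X_1$ with tuples
$e\in X$ and $a\in X_0$; the position of $X_1$ in finitely many standard
orbits; $r$, $g$ and the terms $\tau_u$; the partial functions induced on $X$
by the function symbols and by $\sigma^i$ for $|i|\le r$; and the set $F$ with
its colours. The model $N$ served only to guarantee the following.
\begin{itemize}
\item $\sigma^0$ is the identity, and $r$ bounds the $\sigma$-distances within
$X_1$. The partial functions $\sigma^i$ and $f^{\pm1}$ respect the partition of
$X$, and on $X_1$ they are given by its position. Projections do not lead out
of $X_0$.
\item If $\sigma^iu=u'$ and a projection $p$ is defined at $u$ and $u'$, then
$\sigma^ip(u)=p(u')$.
\item The data suffice to evaluate $\theta(e,a)$, which is true, and to
evaluate $\varphi_c(t)$ for each $(c,t)\in F$.
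\item Let $(c,t),(c,t')\in F$. If $t=\sigma^it'$, then $c(t)=c(t')$. If
$\varphi_c(t)$ is true and $g_c(t)=\sigma^it'$, then $c(t)\ne c(t')$.
\end{itemize}
These conditions can be checked from the data. The formulas $\rho$ arising from
such data are therefore sufficient, form a recursively enumerable set, and
include all those needed for $\rho_\theta$. The sentences
$\forall z\,(\rho\to\exists x\,\theta)$ thus axiomatize closedness.

By induction, $\L_n$, $U_n$ and $\Theta_n$ are recursively enumerable,
uniformly in $n$. Numbering the symbols in order of enumeration makes $\L$
recursive. The complete theory $T$ is the set of $\L$-consequences of $\Theta$.
It is recursively enumerable, and hence decidable.
\end{proof}

\begin{remark}
Theorem \ref{main} also holds with a one-sorted, complete, model complete
simple theory, as in the setting of \cite{KS}. First add to $T$ countably many
sorts that are pure infinite sets. Then replace sorts by disjoint unary
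predicates and functions by their graphs, obtaining $T'$. Let $\Theta'$ consist
of $T'_\sigma$, the translation of $TA$, and axioms giving $\sigma$ infinitely
many cycles of each finite length on each new sort. Every model of $T'_\sigma$
extends to a model of $\Theta'$.

Consider a finite sublanguage containing $\sigma$ and the predicates for all
the sorts its other symbols involve. In it, a model of $\Theta'$ is the
disjoint union of a reduct of a model of $TA$ and a set with a permutation
having infinitely many cycles of each finite length. The theory of such
permutations is model complete. So embeddings between models of $\Theta'$ are
elementary, and $\Theta'$ is the model companion of $T'_\sigma$. The same
decomposition without $\sigma$ shows that $T'$ is complete, model complete and
simple.
\end{remark}

Our theories are not supersimple, since an element of a tape can code an
infinite independent sequence. We do not know whether $TA$ must be simple when
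it exists and $T$ is supersimple.

\end{document}
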